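\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{pro}{Proposition}[section]
\newtheorem{thm}[pro]{Theorem}
\newtheorem{cor}[pro]{Corollary}
\newtheorem{lem}[pro]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[pro]{Definition}
\newtheorem{rems}[pro]{Remarks and examples}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mba}{{\overline{M}}}
\newcommand{\wca}{\mathcal{W}}
\newcommand{\wo}{\mathring{\mathcal{W}}}
\newcommand{\cc}{\mathscr{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\efr}{\mathfrak{e}}
\newcommand{\rfr}{\mathfrak{r}}
\newcommand{\dfr}{\mathfrak{d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bA}{\mathbf{A}}
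\newcommand{\bI}{\mathbf{I}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bh}{\mathbf{h}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\step}[2]{\smallskip\noindent{\bf Step #1.} {\it #2}}

\title[Lefschetz duality for all exponents]{$L^p$ Lefschetz duality on bounded subanalytic manifolds for all exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$L^p$ cohomology, mixed boundary conditions, Lefschetz duality, Hodge theory, subanalytic sets, o-minimal structures}
\subjclass[2020]{58A14, 32B20, 58A12, 57P10, 03C64}

\begin{document}

\begin{abstract}
Let $M$ be a bounded oriented subanalytic manifold whose frontier is divided into two subanalytic sets $A$ and $B$. G.~Valette proved that the $L^p$ cohomology of $M$ with Dirichlet condition on $A$ is dual to its $L^{p'}$ cohomology with Dirichlet condition on $B$, provided $p$ is large or close to $1$. We prove this duality for every $p\in[1,\infty]$, with no assumption on the singularities of $\mba$ or on the way $A$ meets $B$. The Poincar\'e inequality and the $L^p$ Hodge decomposition with mixed boundary conditions follow for every $p\in(1,\infty)$. We also show that the dimensions of these relative cohomology groups change at only finitely many values of $p$.
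\end{abstract}
\maketitle

\section{Introduction}
When the boundary of a compact oriented manifold is divided into two reasonable parts, the cohomology relative to one part is dual to the cohomology relative to the other. In Hodge theory, this duality is realized by harmonic forms with mixed Dirichlet and Neumann conditions. The theory is well understood when the boundary and the interface between its two parts are Lipschitz \cite{gmm,bps}. On singular spaces, $L^p$ cohomology depends on $p$ and on the metric type of the singularities. It was computed for cones and horns by J.~Cheeger \cite{cheeger} and B.~Youssin \cite{youssin}, and for normal algebraic surfaces, with $p=2$, by W.-C.~Hsiang and V.~Pati \cite{hp}. On arbitrary subanalytic sets, the Poincar\'e inequality for functions holds for all exponents \cite{vv}, whereas the results of \cite{shartser,gvpoincare} on forms of higher degree concern extreme values of $p$.

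The work closest to ours is G.~Valette's article \cite{hodge}. Given a bounded oriented subanalytic manifold $M$ of dimension $m$ and a subanalytic subset $A$ of $\delta M:=\mba\setminus M$, he defines relative groups $H^j_p(M,A)$ and proves that integration gives a perfect pairing
\begin{equation}\label{eq_intro}
H^j_p(M,A)\times H^{m-j}_{p'}(M,\delta M\setminus A)\to\R
\end{equation}
when $p$ is sufficiently large or sufficiently close to $1$. The threshold comes from \L ojasiewicz's inequality and depends on $(M,A)$. In general the interval which is left out contains $p=2$.

We show that (\ref{eq_intro}) is well-defined and perfect for all $p$ and all subanalytic $A$ (Theorem \ref{thm_duality}). This includes the exponents at which the dimensions of the groups change, of which there are only finitely many (Theorem \ref{thm_steps}). The Poincar\'e inequality and the Hodge decomposition with mixed conditions are thereby extended to all $p\in(1,\infty)$ (Corollary \ref{cor_poincare} and Theorem \ref{thm_hodge}).

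Two things have to be proved. The first is that integration by parts of forms satisfying complementary conditions leaves no boundary term. In \cite{hodge} this comes from an approximation by bounded forms, which is not available for all $p$. We obtain it in section \ref{sect_density} by applying the method of Meyers and Serrin \cite{ms} to one form or the other, according to the place where a boundary term would sit. The argument is short and applies to many sets $A$ that are not subanalytic.

The second is that $d$ has closed range, and it occupies most of the article. Starting from the tools behind Valette's Lipschitz triangulations \cite{vlt,vreg}, we cut $M$ into pieces on which the metric is equivalent to $\sum e^{-2w_k}dw_k^2$ with $w_1\le\dots\le w_m$ (section \ref{sect_coord}). We replace forms by weighted $\ell^p$ cochains and eliminate the variables $w_m,\dots,w_1$ in this order, so that the thinnest direction always goes first (section \ref{sect_cochains}). Each elimination preserves the cohomology and produces new weights. These involve logarithms at the critical exponents, and we control them by means of the o-minimality of the real exponential field (section \ref{sect_weights}). After $m$ steps a finite dimensional complex is left.

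Several ingredients are classical in origin. Choosing the direction of integration according to the growth of a weight goes back to \cite{cheeger,youssin}, and the comparison of $L^p$ forms with $\ell^p$ cochains to \cite{dodziuk,gks}.

\subsection{Some notations and conventions}
The letter $M$ denotes a bounded oriented subanalytic $\cc^\infty$ submanifold of $\R^n$, of dimension $m\ge1$, with the induced metric. Note that $\delta M$ is compact. We always write $A$ for a subset of $\delta M$, and we set $B:=\delta M\setminus A$ and $p':=p/(p-1)$. Supports are taken in $\mba$.

``Subanalytic'' means globally subanalytic. Unlike in \cite{hodge}, ``definable'' means definable with parameters in the real exponential field, which is o-minimal \cite{wilkie}. We use the basic properties of o-minimal structures \cite{vdd} freely.

We write $f\lesssim g$ if $f\le Cg$ for a constant $C$, and $f\sim g$ if $f\lesssim g\lesssim f$. Constants may depend on $p$. For $w\in\R^l$ we put $w_{<k}:=(w_1,\dots,w_{k-1})$ and $w_0:=0$.

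\section{Definitions and main results}
\subsection{$L^p$ forms with boundary conditions}
We work with the spaces of \cite{hodge}. Let $L^j_p(M)$ be the space of $L^p$ forms of degree $j$. Let $\wca^j_p(M)$ consist of those whose differential in the sense of currents is $L^p$, with norm $\|\omega\|_{L^p}+\|d\omega\|_{L^p}$. We set $\langle\alpha,\beta\rangle:=\int_M\alpha\wedge\beta$ and, for $\alpha\in\wca^j_p(M)$ and $\beta\in\wca^{m-j-1}_{p'}(M)$,
$$T(\alpha,\beta):=\langle d\alpha,\beta\rangle+(-1)^j\langle\alpha,d\beta\rangle .$$
The forms that vanish near $A$, and those that satisfy the {\bf Dirichlet condition on $A$}, are respectively
\begin{align*}
\wo^j_p(M,A)&:=\{\alpha\in\wca^j_p(M):\ A\cap\supp\alpha=\emptyset\},\\
\wca^j_p(M,A)&:=\{\alpha\in\wca^j_p(M):\ T(\alpha,\beta)=0\mbox{ for all }\beta\in\wo^{m-j-1}_{p'}(M,B)\}.
\end{align*}
The $\wca^j_p(M,A)$ form a complex of Banach spaces. We denote by $Z^j_p(M,A)$, $E^j_p(M,A)$, and $H^j_p(M,A)$ its cocycles, coboundaries, and cohomology groups.

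\subsection{The main theorems}
\begin{thm}[Lefschetz duality]\label{thm_duality}
Let $A\subset\delta M$ be subanalytic. For every $p\in[1,\infty]$ and every $j$, the space $H^j_p(M,A)$ is finite dimensional and $\langle\cdot,\cdot\rangle$ induces an isomorphism
$$H^j_p(M,A)\longrightarrow\Hom\big(H^{m-j}_{p'}(M,\delta M\setminus A),\R\big).$$
\end{thm}

For $p=1$ and $p=\infty$ this is contained in \cite[Theorem 2.2 and Corollary 6.2]{hodge}, and we do not reprove it. {\it From now on, $1<p<\infty$.}

We call $A$ {\bf resolvable} if every nonempty closed set $F\subset\delta M$ has a nonempty relatively open subset contained in $A$ or in $B$. Resolvable sets form a Boolean algebra containing the open subsets of $\delta M$. Subanalytic sets are finite unions of locally closed sets, so they are resolvable.

\begin{thm}[Density and Stokes' formula]\label{thm_stokes}
If $A$ is resolvable then $\wo^j_p(M,A)$ is dense in $\wca^j_p(M,A)$, and $T(\alpha,\beta)=0$ for all $\alpha\in\wca^j_p(M,A)$ and $\beta\in\wca^{m-j-1}_{p'}(M,B)$.
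\end{thm}

In the three remaining statements, $A$ is subanalytic.

\begin{thm}[Critical exponents]\label{thm_steps}
There are $1=p_0<p_1<\dots<p_N=\infty$ such that $p\mapsto\dim H^j_p(M,A)$ is constant on each interval $(p_i,p_{i+1})$, for every $j$.
\end{thm}

\begin{cor}[Poincar\'e inequality]\label{cor_poincare}
For all $p\in(1,\infty)$ and all $j$, the space $E^j_p(M,A)$ is closed in $L^j_p(M)$, and for $\omega\in\wca^j_p(M,A)$,
$$\inf_{\theta\in Z^j_p(M,A)}\|\omega-\theta\|_{L^p}\lesssim\|d\omega\|_{L^p}.$$
\end{cor}

Following \cite{hodge}, let $*_p\omega:=\|\omega\|_{L^p}^{2-p}|\omega|^{p-2}*\omega$. The $p$-coexact and the $p$-harmonic forms, with Neumann condition on $B$, are the elements of
\begin{align*}
cE^j_p(M,B)&:=\{\omega\in L^j_p(M):\ *_p\omega\in E^{m-j}_{p'}(M,B)\},\\
\mathscr H^j_p(M,A)&:=\{\omega\in Z^j_p(M,A):\ *_p\omega\in Z^{m-j}_{p'}(M,B)\}.
\end{align*}

\begin{thm}[Hodge decomposition]\label{thm_hodge}
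For all $p\in(1,\infty)$, every element of $L^j_p(M)$ is in a unique way the sum of an element of $E^j_p(M,A)$, an element of $cE^j_p(M,B)$, and an element of $\mathscr H^j_p(M,A)$. Each class of $H^j_p(M,A)$ contains exactly one element of $\mathscr H^j_p(M,A)$, namely its element of least norm.
\end{thm}

\section{Density of the forms that vanish near $A$}\label{sect_density}
We have $T(\chi\alpha,\beta)=T(\alpha,\chi\beta)$ for $\chi\in\cc^\infty(\R^n)$. Moreover $T(\alpha,\beta)=0$ whenever the supports of $\alpha$ and $\beta$ meet in a compact subset of $M$. Hence $\wo^j_p(M,A)\subset\wca^j_p(M,A)$, and both spaces are stable under multiplication by $\chi$. The next lemma is essentially \cite[Proposition 7.4]{hodge}.

\begin{lem}\label{lem_hb}
A form $\alpha\in\wca^j_p(M)$ lies in the closure of $\wo^j_p(M,A)$ if and only if $T(\alpha,\beta)=0$ for all $\beta\in\wca^{m-j-1}_{p'}(M,B)$.
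\end{lem}
\begin{proof}
The condition is necessary by definition of $\wca_{p'}(M,B)$. Conversely, every continuous functional on $\wca^j_p(M)$ can be written $\alpha\mapsto\langle d\alpha,\beta\rangle+\langle\alpha,\beta_0\rangle$ with $\beta,\beta_0$ in $L^{p'}$. Suppose that it vanishes on $\wo^j_p(M,A)$. Testing on forms with compact support in $M$ gives $\beta_0=(-1)^jd\beta$. The functional is then $T(\cdot,\beta)$, and $\beta\in\wca_{p'}(M,B)$. We conclude by the Hahn--Banach theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_stokes}]
Call an open subset of $\mba$ {\it good} if $T(\chi\alpha,\beta)=0$ for all $\alpha\in\wca^j_p(M,A)$, all $\beta\in\wca^{m-j-1}_{p'}(M,B)$, and all smooth $\chi$ supported in it. By partitions of unity, the union $O$ of the good sets is good, and it contains $M$. In view of Lemma \ref{lem_hb}, both assertions follow if $O=\mba$.

Suppose that $F:=\mba\setminus O$ is nonempty. Choose an open set $U\subset\mba$ such that $U\cap F$ is nonempty and contained in $A$ or in $B$. The definition of $O$ is symmetric in $(A,p,j)$ and $(B,p',m-j-1)$, so we may assume that $U\cap F\subset B$. Thus $A\cap U\subset O$.

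Let $\alpha\in\wca^j_p(M,A)$, let $\chi$ be supported in $U$, and let $\ep>0$. Take a locally finite smooth partition of unity $(\chi_i)_{i\ge1}$ on $O$, with compact supports. As $O$ is good, Lemma \ref{lem_hb} shows that $\chi_i\chi\alpha$ is a limit of elements of $\wo^j_p(M,A)$. Multiplying these by fixed cut-off functions, we find $\alpha_i\in\wo^j_p(M,A)$ with
$$\|\alpha_i-\chi_i\chi\alpha\|_{\wca^j_p(M)}<2^{-i}\ep,$$
whose supports are locally finite in $O$ and lie in a fixed compact subset of $U$. The form $\sum\alpha_i$ belongs to $\wca^j_p(M)$ and is $\ep$-close to $\chi\alpha$. It vanishes near each point of $A\setminus U$, and also near each point of $A\cap U$, where the sum is locally finite. Hence $\chi\alpha$ is in the closure of $\wo^j_p(M,A)$. By Lemma \ref{lem_hb}, $U$ is good, which contradicts $U\cap F\neq\emptyset$.
\end{proof}

\section{Logarithmic coordinates on subanalytic manifolds}\label{sect_coord}
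Until section \ref{sect_further}, the set $A$ is subanalytic.

\subsection{Lipschitz systems}
We shall use the following two results of Valette. The first is the regular vector theorem \cite{vlt,vreg} and the second is \cite[Lemma 5.3]{vreg}.

\begin{thm}\label{thm_valette}
\begin{enumerate}[(i)]
\item If $Z\subset\R^n$ is subanalytic with empty interior, some subanalytic bi-Lipschitz homeomorphism of $\R^n$ maps $Z$ into the union of the graphs of finitely many subanalytic Lipschitz functions on $\R^{n-1}$.
\item If $f\ge0$ is a subanalytic function on $\R^n$, there is a finite subanalytic partition of $\R^n$ on each member of which $f$ is either zero or $\sim$ to a product of rational powers of distances to subanalytic sets.
\end{enumerate}
\end{thm}

A {\bf Lipschitz system} consists of subanalytic Lipschitz functions $\zeta_{l,0}\le\dots\le\zeta_{l,N_l}$ on $\R^{l-1}$, for $1\le l\le n$, subject to the following inductive requirement, which also defines its {\bf strata}. The only stratum of $\R^0$ is $\R^0$. On each stratum of $\R^{l-1}$, each function $h_{l,i}:=\zeta_{l,i+1}-\zeta_{l,i}$ is identically zero or everywhere positive. The strata of $\R^l$ are the graphs of the $\zeta_{l,i}$ over the strata of $\R^{l-1}$, together with the nonempty open bands between consecutive graphs.

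Let $\Omega\subset\R^n$ be the union of the strata, which is compact. For $x\in\Omega$ put
$$\rho_l(x):=\min_i|x_l-\zeta_{l,i}(x_{<l})|,\qquad I(x):=\{l:\rho_l(x)>0\}.$$
The $\rho_l$ are Lipschitz, and $I(x)$ takes a constant value $I(S)$ on each stratum $S$. For $l\in I(x)$ we write $x_l=\zeta_{l,i}+u_lh_{l,i}$ with $0<u_l<1$, and we set $z_l:=\log\frac{u_l}{1-u_l}$. We have the following facts.
\begin{enumerate}[(S1)]
\item The map $\pi_S:=(z_l)_{l\in I(S)}$ is locally Lipschitz on the open set $\{I(x)\supset I(S)\}$. It identifies $S$ with $\R^{I(S)}$, and the metric of $S$ is $\sim\sum_{l\in I(S)}\rho_l^2dz_l^2$.
\item If $x'$ is close to $x$ then $I(x')\supset I(x)$, with equality only if $x'$ and $x$ lie in the same stratum.
\item The action of $\R^n$ on $\Omega$ which translates the coordinates $z_l$ in each stratum is continuous.
\end{enumerate}
Indeed, on a band $dx_l=(1-u_l)d\zeta_{l,i}+u_ld\zeta_{l,i+1}+u_l(1-u_l)h_{l,i}\,dz_l$, and the last coefficient is $\sim\rho_l$. This gives (S1). Fact (S2) follows by induction on $n$. For (S3), the formulas $x_l=\zeta_{l,i}+(y_l-i)h_{l,i}$, for $i\le y_l\le i+1$, present $\Omega$ as a quotient of $\prod[0,N_l]$, and the action lifts to a product of flows on intervals.

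By a {\bf fan function} we mean a continuous function which is linear, with rational coefficients, on each cone of a finite rational polyhedral fan.

\begin{pro}\label{pro_system}
Let finitely many subanalytic subsets of $\R^n$, finitely many nonnegative subanalytic functions on $\R^n$, and a bounded set be given. After a subanalytic bi-Lipschitz homeomorphism of $\R^n$, there is a Lipschitz system such that:
\begin{enumerate}[(i)]
\item $\Omega$ contains the bounded set, and each stratum is contained in or disjoint from each given subanalytic set;
\item on each stratum, each given function and each $h_{l,i}$ is either zero or $\sim e^{-\eta(z)}$ for a fan function $\eta$.
\end{enumerate}
\end{pro}
\begin{proof}
We argue by induction on $n$, the case $n=0$ being trivial. By Theorem \ref{thm_valette} (ii), after enlarging the list of sets, we may assume that the functions are distances to closed sets $Y$ of the list. Apply Theorem \ref{thm_valette} (i) to the union of the boundaries of the sets. Adding two large constants of opposite signs and reordering, we get functions $\zeta_{n,i}$ whose graphs $\Gamma_i$ cover these boundaries and enclose the bounded set.

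Let $Y_i$ be the projection of $\pa Y\cap\Gamma_i$ to $\R^{n-1}$. For $x\notin Y$ we have
\begin{equation}\label{eq_dist}
d(x,Y)\sim\min_{i:\,Y_i\ne\emptyset}\big(|x_n-\zeta_{n,i}(x_{<n})|+d(x_{<n},Y_i)\big).
\end{equation}
Apply the induction hypothesis to the functions $h_{n,i}$ and $d(\cdot,Y_i)$, to the projections of the intersections of the given sets with the $\Gamma_i$, and to the projection of the bounded set. Extend the resulting homeomorphism by the identity in $x_n$. Bands are connected and miss the boundaries of the given sets, so (i) holds.

On a stratum, $|x_n-\zeta_{n,i}|$ is a sum of functions $h_{n,i'}$, one of which may be multiplied by $u_n\sim e^{\min(z_n,0)}$ or by $1-u_n\sim e^{-\max(z_n,0)}$. The class of functions described in (ii) is stable under sums, products, and minima, so (ii) follows from (\ref{eq_dist}).
\end{proof}

\subsection{Ordering the scales}
Apply Proposition \ref{pro_system} to the sets $M$, $A$, $B$ and the bounded set $\mba$. Transport the strata and all the above functions back to $\mba$ by the homeomorphism. On each stratum we then have
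\begin{equation}\label{eq_tau}
\rho_l\sim e^{-\tau_l},\qquad \tau_l=|z_l|+\eta_l,\qquad l\in I(S),
\end{equation}
where $\eta_l$ is a fan function of the $z_i$ with $i<l$. As $\tau_l$ is positively homogeneous and $\rho_l$ is bounded, $\tau_l\ge0$.

Let $X$ be the union of the $m$-dimensional strata in $M$. It is open, dense, and of full measure in $M$, and it is a disjoint union of copies of $\R^m$. Let
$$\Delta_k:=\{w\in\R^k:0\le w_1\le\dots\le w_k\},$$
and let $w:X\to\Delta_m$ be the increasing rearrangement of the $\tau_l$. On each stratum of $X$, choose a rational fan on whose cones the $\tau_l$ are linear and the $z_l$ and $\tau_l-\tau_{l'}$ have constant signs. By (\ref{eq_tau}), on each $m$-dimensional cone $w$ is the restriction of a rational linear isomorphism.

\begin{lem}\label{lem_metric}
On each closed $m$-dimensional cone, if $\tau_l$ depends on $z_i$ then $\tau_i\le\tau_l$. The metric of $M$ is $\sim\sum_k e^{-2w_k}dw_k^2$ on this cone, and for any two of its points
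\begin{equation}\label{eq_lip}
|x-x'|\lesssim\sum_k|e^{-w_k(x)}-e^{-w_k(x')}|.
\end{equation}
\end{lem}
\begin{proof}
If the first assertion fails, the cone contains a segment parallel to the $z_i$-axis on which $\tau_l$ is not constant and $\min\tau_i>\max\tau_l$. Dilate it by $t\to\infty$. Its length in $M$ is $\lesssim te^{-t\min\tau_i}$, whereas the values of $\rho_l$ at its endpoints differ by $\gtrsim e^{-t\min\tau_l}$. This is impossible since $\rho_l$ is Lipschitz.

It follows that the forms $e^{-\tau_l}d\tau_l$ are obtained from the forms $e^{-\tau_l}dz_l$ by a bounded triangular matrix with diagonal entries $\pm1$. This gives the second assertion, and (\ref{eq_lip}) follows by integration along a segment.
\end{proof}

\subsection{Fans, meshes, and ends}\label{sect_ends}
For $1\le k\le m$, let $\Lambda_k$ be a set of affine functions of $w_{<k}$ containing $w_{k-1}$. Assume that every nonconstant difference of two elements of $\Lambda_k$ is proportional to $w_l-\lambda$ for some $l<k$ and $\lambda\in\Lambda_l$. We speak of a {\bf cylindrical fan} if each $\Lambda_k$ is a finite set of rational linear forms. We speak of a {\bf mesh} if each $\Lambda_k$ is the sum of such a set and of $\frac1{q_k}\Z$, for some integer $q_k\geq 1$.

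In both cases the hyperplanes $w_l=\lambda$, with $l\le k$ and $\lambda\in\Lambda_l$, cut $\Delta_k$ into relatively open convex sets. They are called the cones, respectively the cells, of {\bf level $k$}. Each is a graph or a band over one of level $k-1$. The cells of a mesh are bounded, and there are finitely many of them up to translation. By choosing $\Lambda_m,\dots,\Lambda_1$ successively, we can include finitely many rational linear hyperplanes in a cylindrical fan, and finitely many rational periodic families of hyperplanes in a mesh.

Fix a cylindrical fan such that the image under $w$ of each cone of $X$ is a union of its cones, and write $\Sigma_k$ for its set of cones of level $k$. We subdivide $X$ accordingly. Each relatively open cone of $X$ is now mapped linearly and bijectively onto an element of $\Sigma_m$, and the same holds for their closures. For $\kappa\in\Sigma_{k-1}$, we denote by $\kappa^+\in\Sigma_k$ the {\bf top band} over $\kappa$, that is, the band which has no upper graph.

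\begin{lem}\label{lem_ends}
Let $\kappa\in\Sigma_{k-1}$ and let $K$ be a cone of $X$ lying over $\kappa^+$. There are a stratum $S\subset\mba$ of dimension $k-1$ and a map $\efr:\kappa\to S$, linear in the coordinates $\pi_S$, such that for $x\in K$ and $\xi=w_{<k}(x)$,
\begin{equation}\label{eq_end}
|x-\efr(\xi)|\lesssim e^{-w_k(x)},\qquad\pi_S(x)=\pi_S(\efr(\xi)).
\end{equation}
We call $\efr$ the {\bf end of level $k$} of $K$. Moreover:
\begin{enumerate}[(a)]
\item Ends are injective, and distinct ends have disjoint images.
\item If $K$ is a face of $K'$ and both have an end of level $k$, the end of $K$ is obtained from that of $K'$ by continuous extension, and they take values in the same stratum.
\item If $K$ has ends $\efr$ and $\efr'$ of levels $k<l$, then $\efr'$ determines $\efr$. If $\efr$ takes values in $M$, so does $\efr'$.
\item If $x\in X$ tends to a point of a stratum $S$ of dimension $k-1<m$, then $w_{<k}(x)$ stays bounded, $w_k(x)\to\infty$, and the cone of $x$ eventually has an end of level $k$ with values in $S$.
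\end{enumerate}
\end{lem}
\begin{proof}
By (\ref{eq_lip}), $x\in K$ has a limit $\efr(\xi)$ when $w_k\to\infty$ with $w_{<k}=\xi$ fixed. This limit is continuous in $\xi$ and satisfies the inequality in (\ref{eq_end}). Let $I$ be the set of indices of the $k-1$ smallest $\tau_l$ on $K$. By Lemma \ref{lem_metric} and (\ref{eq_tau}), the $z_l$ with $l\in I$ are linear functions of $\xi$. In the limit, $\rho_l$ stays away from zero exactly when $l\in I$. Thus $I(\efr(\xi))=I$, and $\efr$ takes values in a single stratum by (S2). This proves (\ref{eq_end}).

For $l\in I$, the difference $\tau_l(\efr(\xi))-\tau_l(x)$ is bounded, by (\ref{eq_tau}) and the continuity of $\rho_l$. Being positively homogeneous, it is zero. So the $\tau_l(\efr(\xi))$ are the coordinates of $\xi$ in a fixed order, and $\efr(\xi)$ determines $\xi$. The equalities between coordinates of $\xi$, and the signs of the $z_l(\efr(\xi))$, are constant on $\kappa$. By (\ref{eq_tau}), a point of $S$ is determined by the $\tau_l$ and the signs of the $z_l$. Hence two ends that agree at one point are equal, which proves (a).

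For (b), let points of $K'$ tend to $x\in K$ in (\ref{eq_end}), and then let $w_k(x)\to\infty$. The extension of a linear map with values in $S$ has values in $S$. For (c), (\ref{eq_end}) shows that $\efr$ is the limit of $\efr'$ as $w_k\to\infty$, and $\delta M$ is closed. Finally, (d) follows from (\ref{eq_tau}), (\ref{eq_end}), and (S2).
\end{proof}

\section{Definable weights on an interval}\label{sect_weights}
In this section and the next, all definable data may depend definably on $p$. We allow ourselves to cut the range of $p$ into finitely many points and intervals, finitely many times. On each piece, the vector spaces and linear maps that we construct, and the number of functions in each of our lists, will be independent of $p$. This is needed only for Theorem \ref{thm_steps}.

\subsection{Two lemmas on definable functions}
\begin{lem}\label{lem_break}
Let $\phi(\xi,s)$ be a definable Lipschitz function on $\R^{k-1}\times\R$. There are finitely many definable Lipschitz functions $\vartheta_i$ on $\R^{k-1}$ with the following property. For each $\xi$ and each interval that contains no $\vartheta_i(\xi)$, either $\pa_s\phi\le-\frac13$ almost everywhere on this interval, or $\pa_s\phi\ge-\frac23$ almost everywhere on it.
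\end{lem}
\begin{proof}
Let $L>0$ be a Lipschitz constant and let $t$ range over $(-\frac23,-\frac13)$. For each $\xi$, only finitely many $t$ make $s\mapsto\phi(\xi,s)-ts$ constant on some interval. On each open cell of a suitable decomposition of the $(\xi,t)$-space, this function therefore has finitely many local extrema $\theta_i(\xi,t)$, each strict and of constant type, and it is monotone on the intervals that they delimit. We may assume that the $\theta_i$ and the extremal values $\Phi_i(\xi,t)$ are $\cc^2$.

Locally, $\Phi_i$ is the maximum or minimum of $\phi(\xi,s)-ts$ over a fixed interval. Hence $|\nabla_\xi\Phi_i|\le L$ and $\pa_t\Phi_i=-\theta_i$, so that
$$\nabla_\xi\theta_i=-\pa_t\nabla_\xi\Phi_i .$$
The components of $\nabla_\xi\Phi_i$ have a bounded number of intervals of monotonicity in $t$. For $\xi$ outside a nowhere dense definable set, we get $\int\sum_i|\nabla_\xi\theta_i|\,dt\le CL$. The set of $t$ such that $(\xi,t)$ is in an open cell and $\sum_i|\nabla_\xi\theta_i|\le6CL$ then has measure at least $\frac16$. It has a bounded number of components, so it meets a fixed finite set.

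Thus finitely many definable open sets cover a dense subset of $\R^{k-1}$, and on each of them, for one value of $t$, the $\theta_i(\cdot,t)$ are $\cc^1$ with bounded gradients. By \cite{kp}, a definable set is a finite union of definable sets on which the inner and euclidean distances are equivalent, and this holds uniformly in families. On such pieces the $\theta_i(\cdot,t)$ are Lipschitz. Let the $\vartheta_i$ be all their McShane extensions, which are definable. The conclusion holds for a dense set of $\xi$, and hence for all $\xi$ by continuity.
\end{proof}

The next lemma is a version with parameters of asymptotic integration in Hardy fields of finite rank \cite{rosenlicht}; see \cite{freni} for related questions. We give a proof in the form that we need.

\begin{lem}\label{lem_int}
If $f$ is a positive definable function on $Y\subset\R^l\times\R$, then $x\mapsto\int_{Y_x}f(x,s)\,ds$ is $\sim$ to a definable function with values in $[0,\infty]$.
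\end{lem}
\begin{proof}
We repeatedly cut $Y$ into finitely many definable families of intervals, on which the functions considered are smooth enough in $s$ and the inequalities considered hold or fail throughout.

Definable functions are piecewise implicitly defined, by \cite{wilkie,jw} and compactness. That is, we may assume that $f=u_1$, where $u=(u_1,\dots,u_r)$ is a definable solution of $r$ polynomial equations in $x,s,u$ and their exponentials, whose jacobian with respect to $u$ does not vanish. For fixed $x$, the derivatives of the $\nu:=2r+2$ functions $s,e^s,u_i,e^{u_i}$ are then rational in these functions, of bounded degree.

The lemma holds on any piece on which $f\sim|\pa_sG|$ for a definable $G$. Start with $y_0:=s$ and $g_0:=f$. Suppose that $f\,ds=|g_i\,dy_i|$ for a definable coordinate $y_i$, and let $\pa_i:=d/dy_i$. If $\pa_ig_i=0$, take $G=g_iy_i$. Otherwise put $v_i:=-g_i/\pa_ig_i$. There are three cases.
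\begin{itemize}
\item If $|\pa_iv_i|\le2$ and $|\pa_iv_i-1|\ge\frac12$, take $G=g_iv_i$, for which $\pa_iG=g_i(\pa_iv_i-1)$.
\item If $|\pa_iv_i|>2$, then $|v_i|\ge2|y_i-y^*|$ for a finite endpoint $y^*$ of the range of $y_i$. Take $G=(y_i-y^*)g_i$, for which $\pa_iG=g_i(1-(y_i-y^*)/v_i)$.
\item If $|\pa_iv_i-1|<\frac12$, continue with $y_{i+1}:=\log|v_i|$ and $g_{i+1}:=g_iv_i/\pa_iv_i$.
\end{itemize}
In the third case $|d\log|g_i||\le2|dy_{i+1}|$. So if the range of $y_{i+1}$ has bounded length on a piece, $|g_i|$ is comparable to its value at a definably chosen point, and the lemma holds on that piece.

It remains to treat the pieces on which the third case occurs for $i=0,\dots,\nu$. The $\nu+1$ functions $v_i$ are rational, of bounded degree, in $\nu$ functions. By counting dimensions, for each $x$ they satisfy a nontrivial polynomial relation of degree at most $N$, with $N$ independent of $x$.

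If $|v_i|\le8N$ for some $1\le i\le\nu$, the range of $y_i$ has bounded length and we are done. Otherwise $|dy_{i+1}/dy_i|\le\frac1{4N}$ for $1\le i\le\nu$. At each point, two terms of the relation have ratio bounded above and below. This means that one of a bounded number of inequalities
$$\Big|\sum_{i=0}^\nu n_iy_{i+1}-b\Big|\le C$$
holds, where the integers $n_i\in[-N,N]$ are not all zero and $b$ depends only on $x$. The derivative of the sum with respect to $y_{\nu+1}$ has absolute value at least $\frac12$. Therefore the range of $y_{\nu+1}$ has bounded length, and we are done again.
\end{proof}

\subsection{Families of norms}
Let $U$ be a finite dimensional vector space. We allow seminorms to take the value $\infty$, with $0\cdot\infty=0$.

\begin{dfn}
A family $|\cdot|_x$ of seminorms on $U$ is {\bf tame} if $|u|_x\sim\max_i\mu_i(x)|\ell_i(u)|$, for finitely many fixed linear forms $\ell_i$ and definable functions $\mu_i$ with values in $[0,\infty]$. It is {\bf moderate} if it is indexed by $\R^k$ and one can take $\mu_i=e^{\phi_i}$ with $\phi_i$ definable and Lipschitz.
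\end{dfn}

\begin{lem}\label{lem_tame}
\begin{enumerate}[(i)]
\item Given two tame families on $U$, there is a finite definable partition of the parameter set such that, on each piece, the $\ell_i$ can be taken for both families to be one and the same basis of the dual of $U$.
\item Tame families are stable under sums, composition with linear maps, and passage to the quotient by a fixed subspace.
\item Let $|\cdot|_x$, $x\in\R^k$, be tame and positive on nonzero vectors, with $|\cdot|_x\sim|\cdot|_{x'}$ for $|x-x'|\le1$. Then the subspace on which $|\cdot|_x$ is finite is independent of $x$, and the family is moderate on it.
\end{enumerate}
\end{lem}
\begin{proof}
(i) We may assume that $\mu_1\ge\mu_2\ge\cdots$. Discard each $\ell_i$ that is a combination of the preceding ones, and complete the rest to a basis with zero coefficients. Any other basis adapted to the same flag gives an equivalent family. Two complete flags have a common adapted basis, up to order.

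(ii) Only quotients need an argument. Apply (i) to the family and to a constant seminorm whose kernel is the given subspace.

(iii) The first claim is clear. Restrict to this subspace and discard the $\ell_i$ that vanish on it. Let $e^{-\phi_i(x)}$ be the dual norm of $\ell_i$ with respect to $\max_j\mu_j(x)|\ell_j|$. Then this maximum equals $\max_i e^{\phi_i(x)}|\ell_i|$. The function $\phi_i$ is definable, and $L:=\sup_{|x-x'|\le1}|\phi_i(x)-\phi_i(x')|$ is finite. So $\phi_i$ is at bounded distance from the definable Lipschitz function $\inf_{x'}(\phi_i(x')+L|x-x'|)$.
\end{proof}

\subsection{A minimization problem}\label{sect_min}
Let $r$ be a moderate family of seminorms and $q$ a moderate family of norms on $U$, both indexed by $(\xi,s)\in\R^{k-1}\times\R$. Let $\theta\le\theta'$ be definable Lipschitz functions of $\xi$, or let $\theta'\equiv\infty$.

A {\bf subdivision} at $\xi$ is a nondecreasing sequence $(s_i)_{0\le i\le L}$, $L\ge1$, with gaps at most $C$, with at most $C$ terms in any unit interval, and with $s_0$ and $s_L$ within $C$ of $\theta(\xi)$ and $\theta'(\xi)$. If $\theta'\equiv\infty$, the sequence is infinite and we put $L=\infty$. The constants below may depend on $C$. For a sequence $F=(F_i)$ in $U$, let
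$$\E(F):=\|r_{\xi,s_i}(F_i)\|_{\ell^p}+\|q_{\xi,s_i}(F_{i+1}-F_i)\|_{\ell^p}.$$
If $L=\infty$, consider the linear forms whose dual norms with respect to the $q_{\xi,s_i}$ form an $\ell^{p'}$ sequence. Let $\overline U$ be the quotient of $U$ by their common kernel; it is independent of $\xi$ and of the subdivision. By H\"older's inequality, a sequence with $\E(F)<\infty$ has a limit $F_L$ in $\overline U$. In both cases we set
$$Q_\xi(u,v):=\inf\{\E(F):F_0=u,\ F_L=v\}.$$

Given subdivisions $(s_i)$ and $(s'_j)$ at points $\xi,\xi'$ with $|\xi-\xi'|\le1$, there is a nondecreasing map $j\mapsto i(j)$ that matches the endpoints and satisfies $|s_{i(j)}-s'_j|\lesssim1$. We call $F\mapsto(F_{i(j)})_j$ a {\bf reindexing}. It preserves the boundary values and increases $\E$ by a bounded factor at most. Hence $Q_\xi$ is independent of the subdivision up to constants, and $Q_\xi\sim Q_{\xi'}$.

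\begin{pro}\label{pro_energy}
The family $Q_\xi$ is tame. If $L=\infty$, every $F$ with $\E(F)<\infty$ and $F_L=0$ is a limit, for $\E$, of finitely supported sequences.
\end{pro}
\begin{proof}
By Lemma \ref{lem_tame} (i), after a finite definable partition of the $\xi$-space, finitely many definable points cut $[\theta,\theta']$ into intervals on each of which $r$ and $q$ are diagonal in a fixed basis. Use a subdivision through these points, and minimize last over the values of $F$ at them. By Lemma \ref{lem_tame} (ii), both assertions reduce to the case $U=\R$. We treat it by truncation, as in the theory of capacities \cite{mazya}.

Write $r_i\ge0$ and $q_i>0$ for the weights, and put
$$r[i,i']:=\Big(\sum_{i\le t\le i'}r_t^p\Big)^{1/p},\qquad \cp[i,i']:=\Big(\sum_{i\le t<i'}q_t^{-p'}\Big)^{-1/p'}.$$
The least value of the second term of $\E$ on sequences with $|F_{i'}-F_i|=1$ is $\cp[i,i']$, and monotone sequences suffice to compute it. Let
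$$\mathsf a:=\inf_{i\ge1}\big(r[0,i]+\cp[0,i]\big),\qquad\mathsf b:=\inf_{i<L}\big(r[i,L]+\cp[i,L]\big).$$
Each of the above sums is comparable to its first term plus the corresponding integral. By Lemma \ref{lem_int}, the quantities $\mathsf a$, $\mathsf b$, $r[0,L]$, and $\cp[0,L]$ are therefore comparable to definable functions of $\xi$.

Assume first that $\cp[0,L]>0$, so that $F_L\in\R$. Then
$$Q(1,0)\sim\mathsf a,\qquad Q(0,1)\sim\mathsf b,\qquad Q(1,1)\sim\min(r[0,L],\mathsf a+\mathsf b).$$
The upper bounds come from monotone and constant sequences. For the lower bounds, consider the first or last index at which $F\le\frac12$, if there is one, and use $r_i\sim r_{i+1}$. If $|u|\le|v|$, replacing $F$ by $\min(|F|,|u|)$ shows that $|u|Q(1,1)\le Q(u,v)$. By the triangle inequality, $|v-u|Q(0,1)\le2Q(u,v)$. Together with the symmetric case this gives
$$Q(u,v)\sim\inf_{t\in\R}\big(|t|Q(1,1)+|u-t|Q(1,0)+|v-t|Q(0,1)\big),$$
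which is tame. If $\cp[0,L]=0$, then $L=\infty$ and $\overline U=0$. In this case $\mathsf a\le r[0,L]$, and the same argument gives $Q(u,0)\sim\mathsf a|u|$.

For the last assertion, let $F^t:=\max(-t,\min(F,t))$. If $\cp[0,\infty]>0$, then $F$ tends to zero, so $F-F^t$ is finitely supported, and $\E(F^t)\to0$ as $t\to0$. If $\cp[0,\infty]=0$, we may assume that $F$ is bounded, since $\E(F-F^t)\to0$ as $t\to\infty$. We then multiply $F$ by optimal sequences decreasing from $1$ to $0$ on $[i,i']$, where $i\to\infty$ and $\cp[i,i']\to0$.
\end{proof}

\section{Homotopy operators for $\ell^p$ cochains}\label{sect_cochains}
\subsection{Coefficient systems}
\begin{dfn}
A {\bf coefficient system} $V$ of level $k$ consists of the following data.
\begin{itemize}
\item For each $\kappa\in\Sigma_k$, a finite dimensional cochain complex $(V_\kappa,\pa)$, with a moderate family of norms $|\cdot|_w$, $w\in\R^k$, in each degree.
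\item For $\kappa\subset\overline{\kappa'}$, chain maps $\gamma:V_\kappa\to V_{\kappa'}$, compatible with composition, such that $|\gamma v|_w\lesssim|v|_w$ for $w\in\kappa$.
\end{itemize}
No bound on $\pa$ is required.
\end{dfn}

Take a mesh that refines the fan. The {\bf type} of a cell $c$ is the set of levels at which its projection is a band. We orient $c$ by the corresponding coordinates and we let $\vol(c)$ be the product of the $e^{-w_l}$, with $l$ in the type of $c$. Here and below, weights are evaluated at the barycenter. Induction on the level gives:
\begin{enumerate}
\item[(F)] If $c$ is a facet of $c'$, the type of $c'$ is that of $c$ with one index $l$ added. The projections of $c$ and $c'$ to level $i$ coincide if and only if $i<l$.
\end{enumerate}

A cochain $a$ assigns to each cell $c\subset\kappa$ of level $k$ an element $a(c)\in V_\kappa$. Its differential is $Da:=\dfr a+(-1)^{\dim c}\pa a$, where $\dfr$ is the cellular coboundary formed with the maps $\gamma$. We set
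$$\|a\|^p:=\sum_c\big(|a(c)|/\vol(c)\big)^p .$$
Let $W(V)$ be the Banach complex of cochains with $\|a\|+\|Da\|<\infty$, and let $W^0(V)$ be the closure of its finitely supported elements.

\subsection{Eliminating the last variable}
Fix a coefficient system $V$ of level $k\ge1$. Apply Lemma \ref{lem_break} to all the functions $\phi$ that occur in its norms, and order the resulting functions as $\vartheta_1\le\dots\le\vartheta_N$. Replace each by the piecewise affine interpolation of its integer part on the standard triangulation of $\Z^{k-1}$. This changes it by a bounded amount.

Let $\lambda_0=w_{k-1}\le\dots\le\lambda_r$ be the increasing rearrangement of the functions $\max(\lambda,w_{k-1})$, where $\lambda$ runs over the set $\Lambda_k$ of the fan. Put $\lambda_{r+1}:=\infty$ and $\ep_j:=\min(1,\lambda_{j+1}-\lambda_j)$. The {\bf marked functions} are the $\lambda_j$ and the functions
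$$\min\big(\max(\vartheta_i,\lambda_j),\lambda_{j+1}-\ep_j\big)+\frac{i\,\ep_j}{N+1},\qquad 1\le i\le N,\quad0\le j\le r.$$
They are at bounded distance from definable Lipschitz functions. Their order, including the equalities between them, is constant on each cone of $\Sigma_{k-1}$. Their graphs lie in finitely many rational periodic families of hyperplanes, and we consider only meshes that contain these.

Let $c\subset\kappa$ be a cell of level $k-1$, with barycenter $\xi$, and put $\sigma:=e^{-\xi_{k-1}}\le1$. The cells of level $k$ over $c$ form a {\bf column}. It consists of graphs, or {\it vertices}, at heights $\xi_{k-1}=s_0<s_1<\cdots$, and of the bands between them, or {\it edges}. The marked vertices cut the column into finitely many {\bf segments}, the last of which is unbounded. The interior of each segment lies in a single cone. By construction, on each segment each $\phi$ satisfies one of the following for all $s\le s'$:
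\begin{equation}\label{eq_slopes}
\phi(s')-\phi(s)\le C-\tfrac13(s'-s)\qquad\mbox{or}\qquad\phi(s')-\phi(s)\ge-C-\tfrac23(s'-s).
\end{equation}

The restriction of a cochain to the column is a pair $\omega=(f,g)$, where $f$ lives on the vertices and $g$ on the edges. Put
$$d\omega:=(\pa f_i,\ f_{i+1}-f_i-\pa g_i)_i,\qquad\|\omega\|_c^p:=\sum_i|f_i|^p+\sum_i(e^{s_i}|g_i|)^p,$$
where the maps $\gamma$ are understood. Let $W(c)$ be the complex of those $\omega$ for which the {\it graph norm} $\|\omega\|_c+\sigma\|d\omega\|_c$ is finite, and let $W^0(c)$ be the closure of its finitely supported elements.

If $c$ is a face of $c'$, each vertex over $c'$ tends to a vertex over $c$, and each edge tends to an edge or to a vertex. Pulling back, with value zero on the edges that collapse, gives uniformly bounded chain maps $\gamma:W(c)\to W(c')$. Write $a_c$ for the restriction of $a$ to the column over $c$, and from now on let $\dfr$ be the coboundary of level $k-1$ formed with these maps. Then, using (F) for the last estimate,
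\begin{equation}\label{eq_fubini}
D=\dfr+(-1)^{\dim c}d,\qquad\|a\|^p\sim\sum_c\big(\|a_c\|_c/\vol(c)\big)^p,\qquad\|\sigma\dfr a\|\lesssim\|a\|.
\end{equation}
The last estimate is where the ordering of the scales is used.

Let $\overline V$ be the quotient of $V_{\kappa^+}$ that section \ref{sect_min} attaches to the norms $e^s|\cdot|_{\xi,s}$. Let $G\omega\in\overline V$ be the sum of $g$ over the unbounded segment. We define $R\omega$ to be the list made of:
\begin{itemize}
\item the values of $f$ at the marked vertices;
\item the sums of $g$ over the bounded segments;
\item the two vectors $G\omega$ and $Gd\omega$.
\end{itemize}
This is a continuous map from $W(c)$ to a finite dimensional space that depends only on $\kappa$. Both $Rd\omega$ and $R\gamma\omega$ are linear functions of $R\omega$ that depend only on the cones involved. Here we use that $\gamma$, being bounded, passes to the quotients $\overline V$.

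\begin{pro}\label{pro_elim}
\begin{enumerate}[(i)]
\item The complex $\widetilde V_\kappa:=R(W(c))$ depends neither on $c\subset\kappa$ nor on the mesh. These complexes form a coefficient system of level $k-1$, whose norms are equivalent to the quotients of the graph norms, uniformly in $c$.
\item The kernel $N(c)$ of $R$ in $W(c)$ is contained in $W^0(c)$.
\item Let $V'$ be a subsystem of $\widetilde V$. Then $R$ defines a continuous surjective chain map
$$\{a\in W(V):Ra_c\in V'\mbox{ for all }c\}\longrightarrow W(V').$$
Its kernel $\mathcal N$ is acyclic and contained in $W^0(V)$.
\end{enumerate}
\end{pro}
\begin{proof}
\step{1}{Proof of (i).} Fix a degree $j$ and a segment, and let $V_*$ be the coefficient complex of its interior. Encode $\omega$ on this segment by
$$F_i:=\Big(f_i,\sum_{t<i}g_t\Big)\in V_*^j\oplus V_*^{j-1},$$
the sum starting at the bottom of the segment. The contribution of the segment to the graph norm is comparable to $\E(F)$, for the moderate families
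$$r(u,u'):=|u|+\sigma|\pa u|,\qquad q(u,u'):=e^s\big(|u'|+\sigma|u-\pa u'|\big).$$
Prescribing $R\omega$ amounts to prescribing $f$ at the marked vertices and the boundary values of $F$ on every segment. On the unbounded one, this is because $F_L-F_0$ corresponds to $(Gd\omega,G\omega)$ in the coordinates $(u-\pa u',u')$.

The quotient norm, taken to be infinite off the image of $R$, is therefore comparable to the sum of the terms $|f|+\sigma|\pa f|$ at the marked vertices and of one term $Q_\xi$ for each segment. This expression is defined for all $\xi\in\R^{k-1}$. By section \ref{sect_min}, it is tame, independent of the mesh up to constants, and comparable at nearby points. It is positive on nonzero vectors since $R$ is continuous. Now Lemma \ref{lem_tame} (iii) applies. The bounds on $\gamma$ pass to the quotients.

\step{2}{A homotopy operator on $N(c)$.} For $\omega=(f,g)\in N(c)$, define $\rfr\omega:=(F,0)$, where on each segment $F_i$ is now the sum of $g$ from the bottom of the segment to the vertex $i$. It vanishes at all marked vertices. We claim that
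\begin{equation}\label{eq_hardy}
\|\rfr\omega\|_c\lesssim\sigma\|\omega\|_c .
\end{equation}
It suffices to treat one segment and one term $e^\phi|\ell|$ of the norm. Put $x_t:=\sigma e^{s_t+\phi(s_t)}|\ell(g_t)|$ and recall that $\sigma e^{s_i}\ge1$. In the first case of (\ref{eq_slopes}),
$$e^{\phi(s_i)}|\ell(F_i)|\lesssim\sum_{t<i}e^{-(s_i-s_t)/3}x_t .$$
In the second case, the sum of $\ell(g)$ over the whole segment is zero. For the unbounded segment, this is because the dual norm of $\ell$ for $e^s|\cdot|$ decays exponentially, so that $\ell$ factors through $\overline V$, and $G\omega=0$. Hence $\ell(F_i)=-\sum_{t\ge i}\ell(g_t)$, and
$$e^{\phi(s_i)}|\ell(F_i)|\lesssim\sum_{t\ge i}e^{-(s_t-s_i)/3}x_t .$$
Both kernels are bounded on $\ell^p$, which proves (\ref{eq_hardy}).

We have $d\rfr\omega=(\pa F,g)$ and $\rfr d\omega=(f-\pa F,0)$, so $d\rfr+\rfr d=1$. In particular $\rfr\omega\in W(c)$. Since $Gd\rfr\omega=G\omega=0$, we get $\rfr\omega\in N(c)$. Moreover $\rfr$ commutes with the maps $\gamma$, because each segment over $c'$ tends to a segment or to a marked vertex over $c$.

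\step{3}{Proof of (ii).} Apply the last assertion of Proposition \ref{pro_energy} to $F$ on the unbounded segment, with $r(u)=|u|+\sigma|\pa u|$ and $q(u)=\sigma e^s|u|$. It shows that $\rfr\omega\in W^0(c)$ for every $\omega\in N(c)$. As $W^0(c)$ is a subcomplex, $\omega=d\rfr\omega+\rfr d\omega\in W^0(c)$.

\step{4}{Proof of (iii).} By (\ref{eq_fubini}), $\|\sigma da\|\lesssim\|a\|+\|Da\|$. So $R$ is continuous, and it is a chain map. On cochains whose columns all lie in the spaces $N(c)$, let $\hat\rfr$ act as $(-1)^{\dim c}\rfr$. By Step 2,
$$D\hat\rfr+\hat\rfr D=1,\qquad\|\hat\rfr a\|\lesssim\|\sigma a\|.$$
Hence $\mathcal N$ is acyclic.

Let $v\in W(V')$. Lift $v$ and $Dv$, column by column and with nearly minimal graph norms, to cochains $\alpha$ and $\beta$. By (\ref{eq_fubini}), the norms of $\alpha$, $\beta$, $\sigma D\alpha$, and $\sigma D\beta$ are finite. The columns of $D\alpha-\beta$ and of $D\beta$ lie in the $N(c)$. Put
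$$a:=\alpha-\hat\rfr(D\alpha-\beta),\qquad\mbox{so that}\qquad Da=\beta-\hat\rfr D\beta .$$
Then $a\in W(V)$ and $Ra=v$, which proves surjectivity.

Finally, let $a\in\mathcal N$ and let $\chi$ be the indicator function of a finite set of cells of level $k-1$. The cochain
$$a^\chi:=D\hat\rfr(\chi a)+\hat\rfr(\chi Da)=\chi a-\hat\rfr(\dfr\chi-\chi\dfr)a$$
lives on finitely many columns, so it belongs to $W^0(V)$ by (ii). By (\ref{eq_fubini}), $\|a-a^\chi\|\lesssim\|(1-\chi)a\|$. Since $D(a^\chi)=(Da)^\chi$, the cochain $a^\chi$ tends to $a$ in $W(V)$ as $\chi$ increases to $1$.
\end{proof}

\subsection{The finite complex of $(M,A)$}\label{sect_finite}
We construct coefficient systems $V^m,\dots,V^0$, where the superscript now indicates the level. For $\kappa\in\Sigma_m$, let $V^m_\kappa$ be the space of real functions on the set of cones of $X$ mapped onto $\kappa$. It is placed in degree $0$ and normed by $e^{-(w_1+\dots+w_m)/p}\max|\cdot|$. If $\kappa\subset\overline{\kappa'}$, each cone over $\kappa'$ has exactly one face over $\kappa$, and $\gamma$ is the corresponding pull-back.

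Each $V^k$ will have the following structure on the cones $\kappa\in\Sigma_k$ that lie over a top band of level $i$, for every $i\le k$.
\begin{enumerate}[(E1)]
\item The normed complex $V^k_\kappa$ is a direct sum of subcomplexes $V^k_{\kappa,\efr}$, indexed by the ends $\efr$ of level $i$.
\item If $\efr$ takes values in $M$, then $V^k_{\kappa,\efr}$ contains a cocycle $1_\efr$ of degree $0$, with $|1_\efr|_w\lesssim e^{-(w_1+\dots+w_k)/p}$ on $\kappa$.
\item The maps $\gamma$ between such cones send the summand of $\efr$ into the summands of the ends $\efr'$ that extend to $\efr$, and they send $1_\efr$ to the sum of these $1_{\efr'}$. Likewise, if $\kappa$ also lies over a top band of a level $i'>i$, the summand of $\efr$ and the cocycle $1_\efr$ are the sums of those of the ends of level $i'$ that determine $\efr$.
\end{enumerate}
For $k=m$, the summand of $\efr$ consists of the functions supported on the cones with end $\efr$, and $1_\efr$ is the indicator function of these cones. Then (E3) follows from Lemma \ref{lem_ends} (b) and (c).

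Suppose that $V^k$ is given, and let $c\subset\kappa$ be a cell of level $k-1$. Let $Y(c)\subset W(c)$ be the subcomplex spanned by:
\begin{enumerate}[(1)]
\item the space $W^0(c)$;
\item for each end $\efr:\kappa\to M$, the cochain equal to $1_\efr$ at the vertices in $\kappa^+$ and to zero elsewhere;
\item for each end $\efr:\kappa\to B$, all the elements of $W(c)$ supported in $\kappa^+$ with values in $V^k_{\kappa^+,\efr}$.
\end{enumerate}
Nothing is added for the ends in $A$, and this is how the Dirichlet condition enters. Put $V^{k-1}_\kappa:=R(Y(c))$. By Proposition \ref{pro_elim} (ii), $Y(c)=R^{-1}(V^{k-1}_\kappa)$.

Reindexing each segment commutes with $R$, and it preserves the three kinds of generators up to finitely supported cochains. So $V^{k-1}_\kappa$ is independent of $c$ and of the mesh. It depends on $p$ only through the quotients $\overline V$ and the subspaces on which certain tame families are finite, in accordance with the convention of section \ref{sect_weights}. By (E3) and Lemma \ref{lem_ends} (b), $\gamma$ maps $Y(c)$ into $Y(c')$. Thus $V^{k-1}$ is a coefficient system.

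Suppose that $\kappa$ lies over a top band of level $i\le k-1$. Then $W(c)$, $Y(c)$, and $R$ split according to the ends $\efr$ of level $i$, which gives (E1). If $\efr$ takes values in $M$, the cocycle equal to $1_\efr$ at all the vertices of the column has norm $\lesssim e^{-(w_1+\dots+w_{k-1})/p}$. It lies in $Y(c)$ by Lemma \ref{lem_ends} (c), and we take its image under $R$ as the new $1_\efr$. This gives (E2), and (E3) is inherited.

The outcome $V^0$ is a single finite dimensional complex.

\section{A de Rham theorem and proof of the main results}\label{sect_proofs}
\begin{thm}\label{thm_derham}
For every $p\in(1,\infty)$ and every $j$, we have $H^j_p(M,A)\simeq H^j(V^0)$.
\end{thm}

A mesh that refines the fan lifts through $w$ to a polyhedral decomposition of $X$, whose cells we denote by $\hat c$. We call the mesh {\bf adapted} if it contains the hyperplanes of the marked functions of all levels, and if this decomposition refines the grid of unit cubes in the coordinates $z$. Adapted meshes exist, since the systems $V^k$ do not depend on the mesh. We fix one.

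The elements of $W(V^m)$ are the real cellular cochains on $X$ with a weighted $\ell^p$ condition. By Lemma \ref{lem_metric}, the volume in $M$ of a cell $\hat c$ is $\sim\vol(w(\hat c))$, and the volume of the adjacent $m$-dimensional cubes is $\sim e^{-(w_1+\dots+w_m)}$.

Put $\D^m:=W(V^m)$ and $R_m:=1$. Let $\D^{k-1}$ be the set of $a\in\D^k$ such that all the columns of $R_ka$ lie in the spaces $Y(c)$, and let $R_{k-1}:=RR_k$. By Proposition \ref{pro_elim} (iii), each $\D^k$ is a closed subcomplex of $W(V^m)$, and $R_k:\D^k\to W(V^k)$ is onto with acyclic kernel. In particular $R_0$ induces isomorphisms
\begin{equation}\label{eq_D0}
H^j(\D^0)\simeq H^j(V^0).
\end{equation}

\subsection{Controlled cochains}
We call $a\in W(V^m)$ {\bf controlled} if the following holds for each end $\efr:\kappa\to M\cup A$, say of level $k$, and each cell $c\subset\kappa$. There is a number $b(c,\efr)$, equal to zero if $\efr$ takes values in $A$, such that for the cells $\hat c$ over $c$ with end $\efr$ and $w_k$ large enough,
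\begin{equation}\label{eq_control}
a(\hat c)=b(c,\efr)\ \mbox{ if }\dim\hat c=\dim c,\qquad a(\hat c)=0\ \mbox{ otherwise.}
\end{equation}
This is equivalent to the following condition.
\begin{enumerate}
\item[(C)] For each stratum $S\subset M\cup A$ there is a linear functional $b$ on the polyhedral chains of $\R^{I(S)}$, equal to zero if $S\subset A$, such that $a(\hat c)=b(\pi_{S*}\hat c)$ for the cells in some neighborhood of $S$.
\end{enumerate}
Indeed, by (\ref{eq_end}), $\pi_{S*}\hat c$ is the polytope $\pi_S\efr(c)$ if $\dim\hat c=\dim c$, and it is zero otherwise. These polytopes are linearly independent by Lemma \ref{lem_ends} (a). As $w_k\to\infty$, the cells in (\ref{eq_control}) approach a compact subset of $S$. Conversely, by Lemma \ref{lem_ends} (d), all the cells that meet a small neighborhood of a point of $S$ are of this kind, for finitely many $c$.

\begin{lem}\label{lem_cochains}
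$\D^0$ is the closure $\G$ of the space of controlled cochains.
\end{lem}
\begin{proof}
The map $R_k$ acts separately over each cell of level $k$ and on each end of level $k$. Let $a\in\D^k$ be controlled. Far enough in the column over $c$, the $\efr$-component of $R_ka$ is then $b(c,\efr)1_\efr$ on the vertices and zero on the edges if $\efr$ takes values in $M$, and it is zero if $\efr$ takes values in $A$. So $a\in\D^{k-1}$. This shows that $\G\subset\D^0$.

We prove by decreasing induction that $R_k^{-1}(W^0(V^k))\subset\G$. For $k=0$ this is the reverse inclusion. For $k=m$ it holds because finitely supported cochains are controlled.

Assume it for $k$. By Proposition \ref{pro_elim} (iii), $\G$ contains $\ker R_{k-1}$, so $R_{k-1}\G$ is closed. It thus suffices to show, for each cell $c\subset\kappa$ of level $k-1$, that the generators of $Y(c)$, extended by zero, lie in $R_k\G$.

For generators of kind (1), this is the induction hypothesis. A generator of kind (2) is the image of the cochain equal to $1$ on the cells $\hat c$ over $c$ with end $\efr$ and $\dim\hat c=\dim c$, and to $0$ elsewhere. By (F) this cochain is in $W(V^m)$, and by Lemma \ref{lem_ends} (c) it is controlled.

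Let $v$ be a generator of kind (3), and let $c_1,c_2,\dots$ be the cells of the column that lie in $\kappa^+$. Let $\chi_i$ be the indicator function of the cells of $X$ over $c_i$ with end $\efr$, and let $\chi:=\sum\chi_i$. The commutator of $D$ with one of these functions involves only incidences for which the index $l$ of (F) has $w_l$ bounded. So multiplication by each of them is bounded on $W(V^m)$. It preserves $\D^k$ and commutes with $R_k$. By Lemma \ref{lem_ends} (c), it also preserves controlled cochains.

Choose $a\in\D^k$ with $R_ka=v$ and $\chi a=a$. By the induction hypothesis, $\chi_ia\in\G$. Given $\ep>0$, there are thus controlled cochains $a_i=\chi_ia_i$ within $2^{-i}\ep$ of $\chi_ia$. Their sum is within $\ep$ of $a$, and we claim that it is controlled. At levels less than $k$, this holds because $w_{<k}$ is bounded on its support. At levels greater than $k$, each condition involves at most one $a_i$. At level $k$, nothing is required of an end in $B$. Hence $a\in\G$.
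\end{proof}

\subsection{Controlled forms}
We call a form {\it flat} if it is locally bounded together with its differential. Let $\omega$ be a flat form on $X$ such that $\omega$ and $d\omega$ are $L^p$. We call it {\bf controlled} if, for each stratum $S\subset M\cup A$, it coincides near $S$ with $\pi_S^*\beta$, for a flat form $\beta$ on $\R^{I(S)}$ which is zero if $S\subset A$.

The map $\pi_S$ is locally Lipschitz, and it is a coordinate projection on each stratum of $X$. Mollifying $\beta$ therefore shows that $d\pi_S^*\beta=\pi_S^*d\beta$ as currents on $M$ near $S$. So controlled forms belong to $\wo_p(M,A)$.

\begin{lem}\label{lem_forms}
Controlled forms are dense in $\wca^j_p(M,A)$.
\end{lem}
\begin{proof}
Let $f$ be a Lipschitz function with compact support in $M$, and let $q<\infty$. We first approximate $f$ in $W^{1,q}$ by controlled Lipschitz functions supported in a given neighborhood of $\supp f$.

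Let $F$ be the set of points $y\in M$ near which $f$ is not a function of $(z_l)_{l\in I(y)}$ alone. By (S2), $F$ is compact, and so is $F\cap S$ if $S$ has least dimension among the strata that meet $F$. Near $S$, let $\tilde f$ be the function of $\pi_S$ that agrees with $f$ on $S$. Let $\chi_\ep$ be a $\frac1\ep$-Lipschitz cut-off function, equal to $1$ within distance $\ep$ of $F\cap S$ and to $0$ beyond distance $2\ep$. On its support $|\tilde f-f|\lesssim\ep$. So $\chi_\ep(\tilde f-f)$ is uniformly Lipschitz, and the measure of its support tends to zero. Hence $f+\chi_\ep(\tilde f-f)$ tends to $f$ in $W^{1,q}$. For this new function, the set $F$ misses $S$, and for small $\ep$ it meets no new stratum of dimension at most $\dim S$. After finitely many such steps, $F$ is empty.

A smooth form with compact support in $M$ is a finite sum of forms $f_0\,df_1\wedge\dots\wedge df_j$ with $f_i\in\cc_0^\infty(M)$. Taking $q=(j+1)p$, we can approximate it by controlled forms with nearby supports. By mollification, the same holds for every element of $\wca^j_p(M)$ with compact support in $M$.

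Now let $\omega\in\wo^j_p(M,A)$, and let $(\chi_i)$ be a locally finite partition of unity on $M$ with compact supports. Approximate $\chi_i\omega$ within $2^{-i}\ep$ as above, keeping the supports locally finite and within distance $2^{-i}$ of $\supp\omega$. The sum of these approximations has its support in $M\cup\supp\omega$, so it is controlled. We conclude by Theorem \ref{thm_stokes}.
\end{proof}

\subsection{Proof of Theorem \ref{thm_derham}}
By (S3), if $U$ is a neighborhood of a stratum $S$, so is the set of points whose translates by $[-C,C]^n$ all lie in $U$. Consequently, an operator that moves supports by a bounded amount in the coordinates $z$, and that commutes with the maps $\pi_S$, preserves the property of being a pull-back near $S$. This applies to all the operators below.

\step{1}{Regularization.} On $\R$, let $\bP f$ be the continuous function which is affine between consecutive integers and takes the value $\int_0^1(4-6t)f(i+t)\,dt$ at $i\in\Z$. It fixes such piecewise affine functions. On $1$-forms, put $\bP(df):=d\bP f$ and $\bA(df):=f-\bP f$, and let $\bA=0$ on functions. These operators have bounded kernels supported near the diagonal, and $1-\bP=d\bA+\bA d$.

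Let $\bP_l$ and $\bA_l$ be these operators in the variable $z_l$, with the usual signs. On the strata where $l\notin I(S)$, put $\bP_l=1$ and $\bA_l=0$. The metric in (S1) is diagonal, and its coefficients are bounded and comparable at nearby points. So these operators are bounded on $L^p$. From now on let
$$\bP:=\bP_1\cdots\bP_n,\qquad\bA:=\sum_l\bP_1\cdots\bP_{l-1}\bA_l .$$
They preserve controlled forms and satisfy $1-\bP=d\bA+\bA d$. By Lemma \ref{lem_forms}, they act on $\wca_p(M,A)$, and $\bP$ induces the identity in cohomology.

\step{2}{Forms and cochains.} The operator $\bP$ is a projection onto the Whitney forms of the grid of unit cubes, that is, the tensor products of the one-dimensional forms in its range. Such a form is determined by its integrals over the cubes of all dimensions. Put $\bI\omega(\hat c):=\int_{\hat c}\bP\omega$. For a cochain $a$, let $\bJ a$ be the Whitney form whose integral over each cube is the value of $a$ on this cube. Both $\bI$ and $\bJ$ are chain maps, and
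$$\bJ\bI=\bP,\qquad\bP\bJ=\bJ.$$

On an $m$-dimensional cube, the $L^p$ norm of a Whitney form is comparable to its supremum times $e^{-(w_1+\dots+w_m)/p}$. The Whitney form dual to a cube has supremum comparable to the inverse of the volume of this cube. Hence $\bI$ and $\bJ$ are bounded for the $L^p$ and $\ell^p$ norms. By (C), they exchange controlled forms and controlled cochains. By Lemmas \ref{lem_cochains} and \ref{lem_forms}, they define chain maps between $\wca_p(M,A)$ and $\D^0$. By Step 1, $\bJ$ is onto in cohomology, for every adapted mesh.

\step{3}{Injectivity.} We use a deformation onto the cubical grid, in the manner of \cite{ff}. In the coordinates $z$, the cells of $X$ are rational polytopes, finite in number modulo integer translations. We can therefore choose small generic rational intervals $O_1,\dots,O_n\subset(0,1)$ such that no point of a closed $j$-dimensional cell satisfies $z_l\in O_l+\Z$ for $j+1$ indices $l$.

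Let $\psi_l:\R\to\R$ be the continuous map that fixes the integers, is affine on each interval of $O_l+\Z$, and is locally constant elsewhere. Let it act on the variable $z_l$, and put $\Psi:=\psi_n\cdots\psi_1$. For every $j$, the map $\Psi$ sends the $j$-dimensional cells into the $j$-skeleton of the grid. So $\Psi_*\hat c$ is a combination of cubes.

Let $\bh_l$ be the prism operator of the straight homotopy between $\psi_l$ and the identity, and put $\bh:=\sum_l\bh_l(\psi_{l-1}\cdots\psi_1)_*$. It is a chain homotopy between $1$ and $\Psi_*$, and it commutes with the $\pi_{S*}$. By (S1), the masses of $\bh\hat c$ and $\Psi_*\hat c$ in $M$ are at most a constant times the volume of $\hat c$. The chains $\bh\hat c$ are made of rational polytopes, finite in number modulo integer translations. So they are cellular for some finer adapted mesh, whose complex $\D^0$ we denote by $\D'$. The transpose of $\bh$ is then bounded and preserves (C), and hence it maps $\D'$ to $\D^0$.

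The restriction of cochains $\D'\to\D^0$ commutes with $R_0$. Indeed, at each level $R$ is obtained by adding up values of $a$ and $Da$ over marked graphs and bands. By (\ref{eq_D0}), this restriction is an isomorphism in cohomology.

Let $a\in\D'$ be a cocycle such that $\bJ a=d\alpha$ with $\alpha\in\wca_p(M,A)$. The cocycle $a_1:=a-D\bI\alpha=a-\bI\bJ a$ satisfies $\bJ a_1=0$, so it vanishes on all cubes. Its restriction to $\D^0$ is therefore the coboundary of $a_1\circ\bh$. It follows that $a_1$, and hence $a$, is exact in $\D'$. Thus $\bJ$ induces an isomorphism $H^j(\D')\simeq H^j_p(M,A)$, and we conclude by (\ref{eq_D0}).\qed

\subsection{Proof of the main results}
\begin{proof}[Proof of Theorem \ref{thm_steps}]
The constructions of section \ref{sect_coord} do not involve $p$. Those of sections \ref{sect_weights} and \ref{sect_cochains} cut $(1,\infty)$ into finitely many points and intervals, on each of which the complex $V^0$ is independent of $p$. Apply Theorem \ref{thm_derham}.
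\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_poincare}]
The space $Z^j_p(M,A)$ is closed in $L^j_p(M)$. By Theorem \ref{thm_derham}, the continuous operator $d:\wca^{j-1}_p(M,A)\to Z^j_p(M,A)$ has range of finite codimension. This range is therefore closed, and the inequality follows from the open mapping theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_duality}]
The groups are finite dimensional by Theorem \ref{thm_derham}. Let $\perp$ denote annihilators for $\langle\cdot,\cdot\rangle$. Theorem \ref{thm_stokes} gives $Z^{m-j}_{p'}(M,B)\subset E^j_p(M,A)^\perp$. Conversely, a form that annihilates $d\wo^{j-1}_p(M,A)$ is closed and satisfies the Dirichlet condition on $B$. So equality holds, and it also holds with $(A,p)$ and $(B,p')$ exchanged. Since the spaces of exact forms are closed, we obtain
\begin{equation}\label{eq_perp}
E^j_p(M,A)^\perp=Z^{m-j}_{p'}(M,B),\qquad Z^j_p(M,A)^\perp=E^{m-j}_{p'}(M,B),
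\end{equation}
as well as the symmetric identities. They say that the pairing (\ref{eq_intro}) is well-defined and nondegenerate in each variable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_hodge}]
We argue as in \cite{hodge}. Let $F$ be a closed subspace of the uniformly convex space $L^j_p(M)$. Every $\omega$ has a unique nearest point $f$ in $F$, and $f$ is characterized by $*_p(\omega-f)\in F^\perp$. Take $F=Z^j_p(M,A)$. By (\ref{eq_perp}), $\omega$ is uniquely the sum of an element $\theta$ of $Z^j_p(M,A)$ and an element of $cE^j_p(M,B)$. Now take $F=E^j_p(M,A)$. By (\ref{eq_perp}) again, $\theta$ is uniquely the sum of an element of $E^j_p(M,A)$ and an element of $\mathscr H^j_p(M,A)$, and the latter has least norm in the class of $\theta$.
\end{proof}

\section{Further remarks}\label{sect_further}
\begin{rems}
We end with some comments on the hypotheses.
\begin{enumerate}
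\item Theorem \ref{thm_stokes} fails for arbitrary $A$. Let $M$ be the unit disk, let $p=2$, and let $A$ be a Bernstein subset of the circle. The compact subsets of $A$ and of $B$ are countable. For each of them there are thus smooth functions, equal to $1$ near it, that tend to $0$ in $W^{1,2}(M)$. It follows that every smooth form on $\R^2$ satisfies the Dirichlet condition both on $A$ and on $B$. However $T(x_1,dx_2)=\pi$.

\item Theorem \ref{thm_duality} fails for arbitrary closed $A$. In the same disk, let $A$ be the closure of the union of a sequence of disjoint closed arcs converging to a point outside them. Let $u_i$ be a smooth function equal to $1$ near the $i$-th arc and to $0$ near the rest of $A$. Elements of $\wca^0_p(M,A)$ have zero trace on all the arcs, so the classes of the $du_i$ in $H^1_p(M,A)$ are linearly independent.

\item The critical exponents are not bounded in terms of the dimension. Let $M=\{0<x<1,\ 0<y<x^a\}$, with $a\ge1$ rational, and let $A=\{0\}$. By Theorem \ref{thm_stokes}, $H^0_p(M,A)\neq0$ exactly when $1$ is a limit of functions vanishing near the origin. Averaging in $y$ shows that this happens exactly when $\int_0^1x^{-a/(p-1)}dx=\infty$, that is, when $p\le a+1$.

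\item It is pointed out in \cite{hodge} that the results for extreme $p$ hold in every polynomially bounded o-minimal structure. The proof of Theorem \ref{thm_stokes} uses no tameness of $M$ at all. Our meshes, however, require the exponents in Theorem \ref{thm_valette} (ii) to be rational, and we do not claim Theorem \ref{thm_duality} for structures with irrational exponents.
\end{enumerate}
\end{rems}

\end{document}
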